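\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{\curvearrowright}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\NN}{\mathbf N}
\newcommand{\FF}{\mathbf F}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\UU}{\mathbf U}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\FC}{FC}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\EL}{EL}

\begin{document}

\title[Actions of Kazhdan groups with a given factor]{Counting the actions of Kazhdan groups with a given von Neumann algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

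\begin{abstract}
We study how many actions of groups with Property (T) can produce the same $II_1$ factor. We prove that a factor arises, even up to amplification, from at most countably many conjugacy classes of free ergodic actions of Kazhdan groups with finite amenable radical. Nothing further is assumed about the actions or the factor. The same holds for $4$-fold mixing free actions of arbitrary ICC Kazhdan groups. For general actions of general Kazhdan groups the statement is false: we construct an ICC Kazhdan group with abelian amenable radical and a continuum of free weakly mixing actions which are pairwise not stably orbit equivalent and have isomorphic crossed products. We also give a factor with Property (T) having a continuum of Cartan subalgebras, pairwise non conjugate by automorphisms.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Ga$ be a countably infinite group and $\Ga\act X$ a free ergodic action preserving a probability measure. The crossed product $L^\infty(X)\rtimes\Ga$ is a $II_1$ factor. Two such actions are \emph{conjugate} if they are isomorphic after an identification of the groups. They are \emph{orbit equivalent} if their orbit equivalence relations are isomorphic, and \emph{W$^*$-equivalent} if their crossed products are isomorphic. Each of these relations implies the next. Allowing restrictions to subsets of positive measure, or to corners, gives the notions of stable orbit equivalence and stable isomorphism.

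Starting with \cite{Co}, Kazhdan's Property (T) has been used to show that little information is lost in passing to equivalence relations or factors: typically, the fibres are countable. For instance, an ICC Kazhdan group is determined by its group factor up to countably many possibilities (\cite[Section 4]{Po}, following \cite{Oz}; see also \cite[Proposition 3.5]{IPV}), although it is not determined uniquely \cite{Zh}. For actions, two general results of this kind are known.
\begin{itemize}
\item An \emph{orbit equivalence} class contains only countably many conjugacy classes of actions of Kazhdan groups (Hjorth \cite{Hj}, Popa and Vaes \cite[Section 6]{PV1}).
\item A \emph{factor with Property (T)} arises from only countably many conjugacy classes of free ergodic actions (Ioana \cite[Theorem 10.7]{Io2}).
\end{itemize}
The crossed product by a Kazhdan group need not have Property (T). So these results leave open the following problem: \emph{does a W$^*$-equivalence class contain only countably many conjugacy classes of actions of Kazhdan groups?} A positive answer follows from the first result when the Cartan subalgebra is known to be unique, as it is for non-elementary hyperbolic groups \cite{PV2}.

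We show that the answer is negative in general and that the amenable radical $\Rad(\Ga)$, the largest amenable normal subgroup of $\Ga$, is the only source of failure. We begin with the positive result. All von Neumann algebras have separable predual; $4$-fold mixing is recalled in Section~\ref{SS:mixing}.

\begin{theorem}\label{T1}
Let $M$ be a $II_1$ factor. Up to conjugacy, there are at most countably many free ergodic actions $\Ga\act X$ such that $\Ga$ has Property (T), $L^\infty(X)\rtimes\Ga$ is stably isomorphic to $M$, and one of the following holds:
\begin{itemize}
\item[(a)] $\Rad(\Ga)$ is finite;
\item[(b)] $\Ga$ is ICC and the action is $4$-fold mixing.
\end{itemize}
\end{theorem}

The group $\Ga$ is allowed to vary in this statement. Condition (a) concerns the group alone, and it holds for example for every infinite simple Kazhdan group. The theorem makes no assertion about decompositions of $M$ outside these two classes.

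When the radical is trivial, neither freeness nor commutativity is needed. The next result applies in particular to ergodic actions on the hyperfinite $II_1$ factor.

\begin{theorem}\label{T2}
Let $\Ga$ be an infinite Kazhdan group with $\Rad(\Ga)=\{e\}$. Let $\sigma$ be an ergodic trace preserving action of $\Ga$ on an amenable tracial von Neumann algebra $A$, and let $M=A\rtimes\Ga$.
\begin{itemize}
\item[(i)] Up to conjugacy, only countably many ergodic trace preserving actions of $\Ga$ on amenable tracial algebras have crossed product isomorphic to $M$.
\item[(ii)] The centralizer of $\sigma(\Ga)$ in $\Aut(A,\tau)$ embeds in $\Out(M)$ as an open subgroup of countable index.
\end{itemize}
\end{theorem}

Conditions (a) and (b) cannot be removed from Theorem~\ref{T1}, even if the group is fixed.

\begin{theorem}\label{T3}
There exists an ICC Kazhdan group $G$, whose amenable radical is abelian of exponent $8$, with a continuum of free weakly mixing actions which are pairwise W$^*$-equivalent and pairwise not stably orbit equivalent.
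\end{theorem}

Without the requirement of Property (T), a group with uncountably many W$^*$-equivalent and not stably orbit equivalent actions was found by Speelman and Vaes \cite{SV}. We also show, in Proposition~\ref{P:Cartan}, that the countability in Ioana's theorem does not extend from group measure space decompositions to arbitrary Cartan subalgebras.

The proof of Theorem~\ref{T1} has two ingredients. The first is the local rigidity of homomorphisms from a Kazhdan group to the unitary group of a factor, combined with separability as in \cite{Co,Oz,Po}. It leaves countably many positions for the canonical unitaries of a crossed product, but gives no control of $L^\infty(X)$. The second is that these unitaries already determine $L^\infty(X)$, up to unitary conjugacy. In case (a), this comes from a boundary argument due to Amrutam, Hartman and Oppelmayer \cite{AHO}. In case (b), it comes from a computation of commutators. For Theorem~\ref{T3}, we insert a classical Gassmann pair of finite permutation actions into a wreath-like product of Chifan, Ioana, Osin and Sun \cite{CIOS1,CIOS2}.

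Section~\ref{S:Prelim} contains the two ingredients, and Section~\ref{S:Proofs} the proofs of Theorems~\ref{T1} and~\ref{T2}. The counter-examples are in Section~\ref{S:Examples}.

\section{Preliminaries}\label{S:Prelim}

\subsection{Crossed products}
Let $\sigma$ be a trace preserving action of $\Ga$ on a tracial von Neumann algebra $(A,\tau)$. The crossed product $N=A\rtimes\Ga$ is generated by $A$ and a group of unitaries $(u_g)_{g\in\Ga}$ such that
$$u_gau_g^*=\sigma_g(a)\quad\text{for all } g,\qquad \tau(au_g)=0\quad\text{for } g\neq e\qquad(a\in A).$$
These properties characterize $(N,\tau)$. Every $x\in N$ has a Fourier expansion $x=\sum_h x_hu_h$, where $x_h=E_A(xu_h^*)$ and $E_A$ is the trace preserving conditional expectation.

We write $\FC(\Ga)$ for the subgroup of elements with finite conjugacy class. It is normal and amenable, hence contained in $\Rad(\Ga)$.

\begin{lemma}\label{L:commutant}
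Assume that $\sigma$ is ergodic and that $F=\FC(\Ga)$ is finite. Then every non-zero projection $d\in N$ commuting with all $u_g$ satisfies $\tau(d)\geq 1/|F|$.
\end{lemma}

\begin{proof}
We have $\sigma_g(d_h)=d_{ghg^{-1}}$ for all $g,h$. Since $\sum_h\Vert d_h\Vert_2^2<\infty$, it follows that $d_h=0$ for $h\notin F$. By ergodicity, $E_A(d)=\tau(d)1$. The Cauchy--Schwarz inequality for $E_A$ gives
$$\Vert d_h\Vert^2=\Vert E_A(d\cdot du_h^*)\Vert^2\leq \Vert E_A(d)\Vert\,\Vert E_A(u_hdu_h^*)\Vert=\tau(d)^2.$$
Hence $1=\Vert d\Vert\leq |F|\,\tau(d)$.
\end{proof}

\subsection{Kazhdan groups and local rigidity}
A group $\Lambda$ with Property (T) has a \emph{Kazhdan pair} $(S,\eps)$. By this we mean a finite set $S\ni e$ and a number $\eps>0$ such that, for every unitary representation $\pi$ and every vector $\xi$, there is an invariant vector $\xi'$ with
$$\Vert\xi-\xi'\Vert\leq\eps^{-1}\max_{s\in S}\Vert\pi(s)\xi-\xi\Vert$$
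(see \cite[Section 1.1]{BHV}). We shall use two known results.

\begin{theorem}[{\cite[Theorem 6.7]{Sh}}]\label{T:Shalom}
Every countable Kazhdan group is a quotient of a finitely presented Kazhdan group.
\end{theorem}

\begin{theorem}[{\cite{Hj}, \cite[Section 6]{PV1}, \cite[Theorem 5.9]{Io1}}]\label{T:OE}
A stable orbit equivalence class contains at most countably many conjugacy classes of free ergodic actions of Kazhdan groups.
\end{theorem}

The next lemma is a form of the intertwining argument of \cite{Co}, adapted to corners of varying size.

\begin{lemma}\label{L:local}
Let $(S,\eps)$ be a Kazhdan pair for $\Lambda$ and let $p,q$ be projections of finite trace in a semifinite von Neumann algebra $(\M,\Tr)$. Let $u:\Lambda\to\UU(p\M p)$ and $v:\Lambda\to\UU(q\M q)$ be homomorphisms. Assume that all non-zero projections in $u(\Lambda)'\cap p\M p$ and in $v(\Lambda)'\cap q\M q$ have trace at least $c>0$, and that
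$$\eta:=\max_{s\in S}\Vert u_s-v_s\Vert_2<\frac{\sqrt c}{1+2/\eps}.$$
Then there exists $w\in\M$ with $ww^*=p$, $w^*w=q$ and $wv_gw^*=u_g$ for all $g\in\Lambda$.
\end{lemma}

\begin{proof}
Since $e\in S$, we have $\Vert p-q\Vert_2\leq\eta$. So $pq$ is within distance $\eta$ of both $p$ and $q$. Consider the unitary representation $\pi(g)x=u_gxv_g^*$ on $pL^2(\M)q$. For $s\in S$,
$$\Vert\pi(s)(pq)-pq\Vert_2\leq\Vert(u_s-v_s)v_s^*\Vert_2+\Vert q-pq\Vert_2\leq2\eta.$$
Hence there is an invariant vector $x$ with $\Vert x-p\Vert_2^2<c$ and $\Vert x-q\Vert_2^2<c$.

Let $x=w|x|$ be its polar decomposition. From $u_gx=xv_g$ we get $u_gw=wv_g$. Thus the projection $p-ww^*$ commutes with $u(\Lambda)$, and
$$\Tr(p-ww^*)=\Vert(p-ww^*)(p-x)\Vert_2^2<c.$$
Therefore $ww^*=p$. In the same way, $w^*w=q$.
\end{proof}

\subsection{Invariant amenable subalgebras}
For $A=\mathbf C$, the following is \cite[Theorem A]{AHO}; see \cite{BC} for an earlier use of central states and \cite{ADJS} for related results on crossed products. The proof is that of \cite{AHO}, with coefficients inserted.

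\begin{proposition}\label{P:boundary}
Let $B$ be an amenable von Neumann subalgebra of $N=A\rtimes\Ga$ with $u_gBu_g^*=B$ for all $g\in\Ga$. Then $B\subset A\rtimes\Rad(\Ga)$.
\end{proposition}

\begin{proof}
Let $Z$ be the Furstenberg boundary of $\Ga$. Every non-empty closed invariant set of probability measures on $Z$ contains all Dirac masses, and the kernel of the action on $Z$ is $\Rad(\Ga)$ (see \cite[Proposition 7]{Fu}).

Fix $z_0\in Z$. For $f\in C(Z)$, let $m(f)$ be the operator on $L^2(N)=\bigoplus_hL^2(A)u_h$ which multiplies the summand of index $h$ by $f(hz_0)$. Then $m(f)$ commutes with $A$, and $u_gm(f)u_g^*=m(f_g)$, where $f_g(z)=f(g^{-1}z)$.

Let $\mathcal C$ be the set of states $\varphi$ on $\B(L^2(N))$ such that $\varphi|_N=\tau$ and $\varphi(bT)=\varphi(Tb)$ for all $b\in B$ and all $T$. As $B$ is injective, $E_B$ extends to a conditional expectation $\B(L^2(N))\to B$. Its composition with $\tau$ lies in $\mathcal C$. So $\mathcal C$ is non-empty; it is also weak$^*$ compact and invariant under conjugation by the $u_g$.

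Let $g\notin\Rad(\Ga)$. Choose $z\in Z$ with $g^{-1}z\neq z$, and $f\in C(Z)$ with $f(z)=1$ and $f(g^{-1}z)=0$. By the above, there is $\varphi\in\mathcal C$ with $\varphi\circ m=\delta_z$. Then $m(C(Z))$ lies in the multiplicative domain of $\varphi$. For $a\in A$ and $b\in B$, we obtain
$$\tau(bau_g)=\varphi(bau_gm(f))=\varphi(b\,m(f_g)au_g)=\varphi(m(f_g)au_gb)=0.$$
So all Fourier coefficients of $b$ outside $\Rad(\Ga)$ vanish.
\end{proof}

\subsection{Multiply mixing actions}\label{SS:mixing}
An action $\sigma$ on $A=L^\infty(X)$ is \emph{$4$-fold mixing} if, for all $a_1,\dots,a_4\in A$,
$$\tau\big(\sigma_{g_1}(a_1)\cdots\sigma_{g_4}(a_4)\big)\longrightarrow\tau(a_1)\cdots\tau(a_4)$$
whenever $g_i^{-1}g_j\to\infty$ for all $i\neq j$. The same then holds for two or three functions.

\begin{proposition}\label{P:mixing}
Let $\Ga$ be an infinite ICC group with a $4$-fold mixing action on $A=L^\infty(X)$. Let $b\in A\rtimes\Ga$ be a unitary such that $\tau(bu_g)=0$ and $b$ commutes with $u_gbu_g^*$, for every $g\in\Ga$. Then $b\in A$.
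\end{proposition}

\begin{proof}
By Neumann's lemma, $\Ga$ is not a finite union of cosets of centralizers of non-trivial elements. So there is a sequence $(g_n)$ such that, for all $k,k'\neq e$, we have $g_nkg_n^{-1}\neq k'$ for large $n$. Then $g_n$, $g_nkg_n^{-1}$ and $g_n^{-1}kg_n$ tend to infinity for every $k\neq e$.

Let $x=\sum_{h\in K}x_hu_h$, where $K\ni e$ is finite and $\tau(x_h)=0$ for all $h$. Set $y_n=u_{g_n}xu_{g_n}^*$. We claim that
\begin{equation}\label{E:limit}
\lim_n\tau(xy_nx^*y_n^*)=\Vert x_e\Vert_2^4.
\end{equation}
Write $g=g_n$. The trace in question is the sum of the terms
$$\tau\big(x_h\,\sigma_{hg}(x_k)\,\sigma_g(x_l^*)\,\sigma_{glg^{-1}}(x_m^*)\big)$$
over all $h,k,l,m\in K$ with $hgkg^{-1}=glg^{-1}m$. For $n$ large, there are three cases.
\begin{itemize}
\item If $h=e$, then $k=l$ and $m=e$. The term is $\tau(x_e\sigma_g(|x_k|^2)\sigma_{gkg^{-1}}(x_e^*))$. It tends to $\Vert x_e\Vert_2^4$ if $k=e$, and to $0$ otherwise.
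\item If $h\neq e$ and $l=e$, then $k=e$ and $m=h$. The term is $\tau(|x_h|^2\sigma_{hg}(x_e)\sigma_g(x_e^*))$, which tends to $0$.
\item If $h\neq e$ and $l\neq e$, the six quotients formed from $e,hg,g,glg^{-1}$ are
$$hg,\quad g,\quad glg^{-1},\quad g^{-1}h^{-1}g,\quad lg^{-1},\quad g^{-1}h^{-1}glg^{-1}=kg^{-1}m^{-1}.$$
They all tend to infinity, so the term tends to $0$ along the indices $n$ for which it is present.
\end{itemize}
This proves \eqref{E:limit}.

Let $\delta>0$. By Kaplansky's theorem, there is a finite Fourier sum $x'$ with $\Vert x'\Vert\leq1$ and $\Vert x'-b\Vert_2\leq\delta$. Put $x=x'-E_{L(\Ga)}(x')$, where $L(\Ga)$ is the algebra generated by the $u_g$. Then $x$ has the form considered above and $\Vert x\Vert\leq2$. Since $E_{L(\Ga)}(b)=0$, we also have $\Vert x-b\Vert_2\leq\delta$. As $b$ is a unitary commuting with its conjugates, $|\tau(xy_nx^*y_n^*)-1|\leq32\delta$ for all $n$. Using \eqref{E:limit} and letting $\delta\to0$, we find $\Vert E_A(b)\Vert_2=1$. Hence $b\in A$.
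\end{proof}

\section{Proofs of Theorems~\ref{T1} and~\ref{T2}}\label{S:Proofs}

\subsection{Proof of Theorem~\ref{T1}}
Suppose that $(\Ga_i\act X_i)_{i\in I}$ is an uncountable family of pairwise non conjugate actions as in the statement. Let $\M=M\ot\B(\ell^2)$, with a fixed trace $\Tr$. Put $A_i=L^\infty(X_i)$ and identify $A_i\rtimes\Ga_i$ with $p_i\M p_i$, where $\Tr(p_i)<\infty$. We shall repeatedly replace $I$ by an uncountable subset.

\medskip\noindent
$\bullet$ \emph{First step: reduction to one group of unitaries.}
There are countably many finitely presented groups. By Theorem~\ref{T:Shalom}, we may therefore assume that all $\Ga_i$ are quotients of a single Kazhdan group $\Lambda$. Let $(S,\eps)$ be a Kazhdan pair for $\Lambda$. The canonical unitaries define homomorphisms $u^i:\Lambda\to\UU(p_i\M p_i)$, with $\Ga_i=\Lambda/\ker u^i$.

Under either (a) or (b), the group $\FC(\Ga_i)$ is finite. So we may assume that, for some $c>0$,
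$$\Tr(p_i)\geq c\,|\FC(\Ga_i)|\qquad\text{for all } i\in I.$$
By Lemma~\ref{L:commutant}, the non-zero projections of $u^i(\Lambda)'\cap p_i\M p_i$ then have trace at least $c$. Since $L^2(\M)^S$ is separable, we may also assume that
$$\max_{s\in S}\Vert u^i_s-u^j_s\Vert_2<\frac{\sqrt c}{1+2/\eps}\qquad\text{for all } i,j\in I.$$

Fix $j\in I$. By Lemma~\ref{L:local}, every $u^i$ is carried onto $u^j$ by a partial isometry from $p_i$ to $p_j$. In particular the kernels agree, and all $\Ga_i$ are equal to one group $\Ga$. After transporting $A_i$ by this partial isometry, we have
$$N:=p_j\M p_j=A_i\rtimes\Ga\qquad\text{for all } i\in I,$$
with the same canonical unitaries $u_g$ in all these decompositions.

\medskip\noindent
$\bullet$ \emph{Second step: the case where $H=\Rad(\Ga)$ is finite.}
Proposition~\ref{P:boundary} shows that $A_i\subset A_j\rtimes H$. Since $H$ acts freely, $A_j\rtimes H$ is a matrix algebra over $L^\infty(X_j/H)$. The subalgebras $A_i$ and $A_j$ are maximal abelian in $N$, hence in this matrix algebra. They are therefore unitarily conjugate \cite{Ka}. So all the actions $\Ga\act X_i$ are orbit equivalent, which contradicts Theorem~\ref{T:OE}.

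\medskip\noindent
$\bullet$ \emph{Third step: the case where $\Rad(\Ga)$ is infinite.}
Now $\Ga\act X_j$ satisfies (b). Every unitary $b\in A_i$ with $\tau(b)=0$ satisfies the assumptions of Proposition~\ref{P:mixing}, so it lies in $A_j$. Such unitaries generate the diffuse abelian algebra $A_i$. Hence $A_i\subset A_j$, and $A_i=A_j$ by maximality. The actions on $X_i$ and $X_j$ are thus conjugate, which is again a contradiction. \qed

\subsection{Proof of Theorem~\ref{T2}}
The group $\Ga$ is ICC. By Lemma~\ref{L:commutant}, the canonical unitaries of any ergodic crossed product by $\Ga$ have trivial relative commutant. In particular, $M$ is a $II_1$ factor. Let $(S,\eps)$ be a Kazhdan pair for $\Ga$.

\medskip\noindent
\textbf{Claim.} Let $M=B\rtimes\Ga=B'\rtimes\Ga$ be two decompositions given by ergodic actions on amenable algebras, with canonical unitaries $v_g$ and $v'_g$. If $\Vert v_s-v'_s\Vert_2<(1+2/\eps)^{-1}$ for all $s\in S$, there is $w\in\UU(M)$ with
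$$wB'w^*=B\qquad\text{and}\qquad wv'_gw^*=v_g\quad\text{for all } g\in\Ga.$$

Indeed, Lemma~\ref{L:local} with $p=q=1$ and $c=1$ provides a unitary $w$ satisfying the second condition. Proposition~\ref{P:boundary}, applied to each of the two decompositions, gives the first.

\medskip
Assertion (i) follows from the Claim and the separability of $L^2(M)^S$.

For (ii), let $C$ be the centralizer. Its elements extend to automorphisms of $M$ fixing every $u_g$. Since $u(\Ga)'\cap M=\mathbf C1$, we have $C\cap\Inn(M)=\{\mathrm{id}\}$. Let $\theta\in\Aut(M)$ satisfy $\Vert\theta(u_s)-u_s\Vert_2<(1+2/\eps)^{-1}$ for $s\in S$. By the Claim, there is a unitary $w$ such that $\Ad(w)\theta$ preserves $A$ and fixes every $u_g$; that is, $\Ad(w)\theta\in C$. So $\Inn(M)C$ is an open subgroup of the Polish group $\Aut(M)$, and it has countable index. \qed

\section{On the hypotheses of Theorem~\ref{T1}}\label{S:Examples}

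\subsection{Proof of Theorem~\ref{T3}}
The argument has five steps.

\medskip\noindent
$\bullet$ \emph{First step: a Gassmann pair.}
Let $V=\ZZ/8\ZZ$ and let $U=\{1,3,5,7\}$ be its group of units. The map $z:U\to V$ given by
$$z(1)=z(7)=0,\qquad z(3)=z(5)=4$$
is a homomorphism whose values are fixed by $U$. Let $L$ be the free group of rank two, with a surjection $L\to U$, $l\mapsto\bar l$. Put $D=V\rtimes L$. For $i=0,1$, define an action $\alpha^i$ of $D$ on the set $V$ by
$$\alpha^i(v,l)x=\bar lx+v+i\,z(\bar l).$$
Since $z(a)\in(a-1)V$ for all $a\in U$, each element of $D$ has as many fixed points under $\alpha^0$ as under $\alpha^1$. So the permutation representations $\pi^0$ and $\pi^1$ on $\ell^2(V)$ have the same character, and there is a unitary $W$ with $W\pi^1(d)W^*=\pi^0(d)$ for all $d\in D$.

On the other hand, $L$ has exactly two fixed points under $\alpha^0$, namely $0$ and $4$. It has none under $\alpha^1$, because the equations $7x=x$ and $3x+4=x$ are incompatible.

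\medskip\noindent
$\bullet$ \emph{Second step: free actions of $D$.}
Let $Y=[0,1]^L$, with the Bernoulli action of $L$. For $t\in[0,1]$, let $Z_t=[0,1]\times V\times Y$ with the product measure. An element $d=(v,l)$ acts on $Z_t$ by
$$d(r,x,y)=\begin{cases}(r,\alpha^1(d)x,ly)&\text{if } r<t,\\ (r,\alpha^0(d)x,ly)&\text{if } r\geq t.\end{cases}$$
This action is free. Let $P_t=L^\infty(Z_t)\rtimes D$. We claim that there is a trace preserving isomorphism
\begin{equation}\label{E:theta}
\theta_t:P_t\to P_0\qquad\text{with}\qquad\theta_t(u_d)=u_d\quad\text{for all } d\in D.
\end{equation}

To see this, let
$$P=L^\infty[0,1]\ot\B(\ell^2(V))\ot(L^\infty(Y)\rtimes L).$$
Embed $L^\infty(Z_t)$ in $P$ by using diagonal matrices in the middle factor. For $d=(v,l)$, set
$$\widetilde u_d=\big(1_{[0,t)}\otimes\pi^1(d)+1_{[t,1]}\otimes\pi^0(d)\big)\otimes u_l.$$
These unitaries implement the action on $Z_t$. For $d\neq e$, the unitary $\widetilde u_d$ is orthogonal to $L^\infty(Z_t)$: either $l\neq e$, or both $\pi^i(d)$ are non-trivial translations and have zero diagonal. Diagonal matrices and translations generate $\B(\ell^2(V))$, so $L^\infty(Z_t)$ and the $\widetilde u_d$ generate $P$. This identifies $P_t$ with $P$. Conjugation by $(1_{[0,t)}\otimes W+1_{[t,1]}\otimes1)\otimes1$ sends $\widetilde u_d$ to $1\otimes\pi^0(d)\otimes u_l$, which does not depend on $t$. This proves \eqref{E:theta}.

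\medskip\noindent
$\bullet$ \emph{Third step: the group $G$.}
We use the following theorem of Chifan, Ioana, Osin and Sun (\cite{CIOS1,CIOS2}; see also \cite{CDI}). For every finitely generated group $D$, there is a countable Kazhdan group $G$ with an exact sequence
$$1\longrightarrow K=\bigoplus_{q\in Q}D_q\longrightarrow G\longrightarrow Q\longrightarrow1,$$
such that $D_q\cong D$ and $gD_qg^{-1}=D_{gq}$. Here $G$ acts on $Q$ by left translations. We apply this to our group $D$. The group $Q$ is infinite, since otherwise a finite index subgroup of $G$ would map onto $L$.

Choose a section $s:Q\to G$ with $s(e)=e$. Identify $D$ with $D_e$, and with $D_q$ by means of conjugation by $s(q)$. Let $c(g,q)\in D$ be the $D_e$-component of $s(gq)^{-1}gs(q)\in K$. The definitions give the following properties:
\begin{itemize}
\item[(1)] $c(gh,q)=c(g,hq)c(h,q)$;
\item[(2)] for $k\in K$, the element $c(k,q)$ is the $D_q$-component of $k$;
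\item[(3)] conjugation by $g$ sends $d\in D_q$ to $c(g,q)\,d\,c(g,q)^{-1}\in D_{gq}$.
\end{itemize}

By (3), the abelian group $V^{(Q)}=\bigoplus_QV$ is normal in $G$. The image of $\Rad(G)$ in $G/V^{(Q)}$ meets the normal subgroup $L^{(Q)}$ trivially, because $L$ has trivial amenable radical. So this image centralizes $L^{(Q)}$. It therefore maps trivially to $Q$, lies in $L^{(Q)}$, and is trivial. Thus $\Rad(G)=V^{(Q)}$. In particular $\FC(G)\subset K$. The conjugates of a non-trivial element of $K$ have infinitely many different supports in $Q$, so $G$ is ICC.

\medskip\noindent
$\bullet$ \emph{Fourth step: the actions and their crossed products.}
We use the product actions attached to the cocycle $c$, as in \cite{CIOS1,CDI}. Let $X_t=Z_t^Q$. By (1), the formula
$$(gx)_{gq}=c(g,q)x_q$$
defines a measure preserving action of $G$ on $X_t$.

This action is free. For $K$, this follows from (2) and the freeness of $D\act Z_t$. If $g\notin K$, the coordinates $x_q$ and $x_{gq}$ are independent and have no atoms, so $gx\neq x$ almost surely. The action is also weakly mixing: any finite set of coordinates is moved off itself by some $g\in G$, and functions of these coordinates are then independent of their $g$-translates.

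By (2), we have $L^\infty(X_t)\rtimes K=\overline{\bigotimes}_{q\in Q}P_t$. By (3) and the definition of the action, $\Ad(u_g)$ sends an element $a\in P_t$ in position $q$ to $u_{c(g,q)}au_{c(g,q)}^*$ in position $gq$. It follows from \eqref{E:theta} that
$$\Theta_t=\bigotimes_{q\in Q}\theta_t:\ L^\infty(X_t)\rtimes K\longrightarrow L^\infty(X_0)\rtimes K$$
intertwines the automorphisms $\Ad(u_g)$ for $g\in G$, and sends $u_k$ to $u_k$ for $k\in K$. Therefore
$$\sum_qa_qu_{s(q)}\longmapsto\sum_q\Theta_t(a_q)u_{s(q)}\qquad\big(a_q\in L^\infty(X_t)\rtimes K\big)$$
is a trace preserving $*$-isomorphism between the algebras of finite sums of this form. It extends to an isomorphism $L^\infty(X_t)\rtimes G\cong L^\infty(X_0)\rtimes G$.

\medskip\noindent
$\bullet$ \emph{Fifth step: recovering the parameter.}
View $L$ as a subgroup of $D_e\subset G$; it acts only on the coordinate $x_e$. The kernel $L_0$ of $L\to U$ is ergodic on $Y$ and acts trivially on $[0,1]\times V$. So the space of ergodic components of $L_0\act X_t$ is
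$$[0,1]\times V\times Z_t^{Q\setminus\{e\}}.$$
By the first step, the set of $L$-fixed points in this space has measure $(1-t)/4$. Hence the $G$-spaces $X_t$ are pairwise non isomorphic.

Since $G$ is finitely generated, $\Aut(G)$ is countable. So each $X_t$ is conjugate to only countably many others. By Theorem~\ref{T:OE}, stable orbit equivalence partitions the parameter set $[0,1]$ into countable classes. Choosing one parameter in each class gives the required continuum of actions. \qed

\subsection{General Cartan subalgebras}
Recall that a Cartan subalgebra is a maximal abelian subalgebra whose normalizer generates the factor. If one counts all of them, and not only those coming from group actions, then even Property (T) for the factor does not give countability.

\begin{proposition}\label{P:Cartan}
There exists a $II_1$ factor with Property (T) which has a continuum of Cartan subalgebras, pairwise non conjugate by automorphisms.
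\end{proposition}

\begin{proof}
Let $J$ be the ring of operators on $\bigoplus_{\NN}\FF_2$ generated by the forward and backward shifts, where $\FF_2$ is the field with two elements. It contains the ideal $J_0$ of finite matrices, spanned by the matrix units $e_{ij}$. Every element of $J$ is the sum of a banded Toeplitz matrix and an element of $J_0$. So an element outside $J_0$ has only finitely many zero rows and finitely many zero columns. Extend the trace on $J_0$ to a linear map $f:J\to\FF_2$.

Let $E=J^3\oplus J^3$ be the additive group of pairs $(x,y)$, with $x$ a column and $y$ a row. The elementary group $\Lambda=\EL_3(J)$ acts on $E$ by $\gamma(x,y)=(\gamma x,y\gamma^{-1})$. For every finitely generated unital ring $R$, the group $\EL_3(R)$ has Property (T) \cite{EJ}, and the pair $(R^2\rtimes\EL_2(R),R^2)$ has relative Property (T) \cite{Kas}. Applying this to $J$ and to its opposite ring, we see that $E\rtimes\Lambda$ has Property (T).

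The bicharacter
$$\mu\big((x,y),(x',y')\big)=(-1)^{f(yx')}$$
is $\Lambda$-invariant, so it extends to a $2$-cocycle on $E\rtimes\Lambda$. Let $M=L_\mu(E\rtimes\Lambda)$ be the twisted group von Neumann algebra.

Let $T\subset\NN$ be infinite with infinite complement. Let $E_T$ consist of the pairs $(x,y)$ such that the entries of $x$ lie in the span of $\{e_{ij}:j\in T\}$ and those of $y$ in the span of $\{e_{ij}:i\notin T\}$. These spans are a left and a right ideal of $J$, so $E_T$ is normal in $E\rtimes\Lambda$. The cocycle $\mu$ is trivial on $E_T$. Hence $A_T=L(E_T)$ is an abelian subalgebra of $M$, normalized by all canonical unitaries.

We check that $A_T$ is maximal abelian. For $\gamma\neq1$, the set $(\gamma-1)E_T$ is infinite: a vector not fixed by $\gamma$ can be placed in any column $j\in T$ of $x$. So the elements outside $E$ have infinite $E_T$-conjugacy classes, and the Fourier support of any $a\in A_T'\cap M$ lies in $E$. A pair $(x',y')$ in this support satisfies
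$$f(yx')+f(y'x)=0\qquad\text{for all }(x,y)\in E_T.$$
Testing on matrix units shows that the entries of $y'$ have zero rows at the indices in $T$, and that the entries of $x'$ have zero columns at the indices outside $T$. All these entries therefore lie in $J_0$, and $(x',y')\in E_T$.

Thus $A_T$ is a Cartan subalgebra. The centre of $M$ lies in $A_T\cap A_{\NN\setminus T}=\mathbf C1$, so $M$ is a $II_1$ factor. It has Property (T): on any $M$-bimodule, $\xi\mapsto u_g\xi u_g^*$ is a unitary representation of $E\rtimes\Lambda$ whose invariant vectors are central.

Suppose that $j\in T\setminus T'$. The elements $g_n=((e_{nj},0,0),0)$ of $E_T$ lie in distinct cosets of the normal subgroup $E_{T'}$. Hence $\Vert E_{A_{T'}}(au_{g_n}b)\Vert_2\to0$ when $a,b$ are canonical unitaries, and then for all $a,b\in M$ by approximation. So $A_T$ and $A_{T'}$ are not unitarily conjugate. Finally, $\Out(M)$ is countable by Property (T) \cite{Co,CJ}. Each $\Aut(M)$-orbit therefore contains only countably many of the $A_T$, and the proposition follows.
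\end{proof}

\end{document}
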